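\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DTW}{\mathrm{DTW}}
\newcommand{\br}{\underline{R}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{On the Computational Hardness of\\ Dynamic Time Warping and Closest Pair}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

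\begin{abstract}
Dynamic time warping (DTW) is a standard measure of similarity between two sequences of $N$ points. Since the 1960s it has been computed by an $O(N^2)$ dynamic program. Gold and Sharir beat this bound on the real RAM for points on a line and for polyhedral norms. For the Euclidean plane, no $o(N^2)$ algorithm has been found, and the known near-quadratic lower bounds depend on unproven hypotheses.

We settle the Euclidean case on the real RAM. Unconditionally, DTW in the plane requires $\Omega(N^2)$ time, even for randomized algorithms with unit-cost square roots. The same method applies in large dimension. We show that finding the closest pair among $N$ points in $\R^N$ requires $N^{\omega-o(1)}$ time, where $\omega$ is the matrix multiplication exponent, so computing the whole Gram matrix is essentially optimal. Both bounds hold for randomized algebraic computation trees on exact real inputs.

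Our proofs adapt an idea that Saha, Xu, Ye and Yu used for transformers: add an auxiliary variable to each subproblem, separate the subproblems with the Baur--Strassen theorem, and apply a direct sum bound. Our algorithms output a single bit, so we differentiate their intermediate values instead, at an input where many candidate solutions are almost tied.
\end{abstract}

\section{Introduction}

Dynamic time warping \cite{Vin68,SC78} is used to compare speech signals, handwriting, trajectories and other sequential data. For sequences of points $P=(p_1,\dots,p_N)$ and $Q=(q_1,\dots,q_N)$, it is defined as
\[
\DTW(P,Q)=\min_{\pi}\sum_{(i,j)\in\pi}\|p_i-q_j\|,
\]
where $\pi$ ranges over monotone paths from $(1,1)$ to $(N,N)$ in the $N\times N$ grid. The textbook algorithm computes all $N^2$ distances and fills in a table in $O(N^2)$ time.

Under the Strong Exponential Time Hypothesis, DTW requires $N^{2-o(1)}$ time \cite{ABV15,BK15}. This leaves room for small savings, and some have been found. Gold and Sharir \cite{GS18} gave a real RAM algorithm with running time $O(N^2/\log\log N)$ for points on a line, and for polyhedral norms such as $\ell_1$ and $\ell_\infty$ in any fixed dimension. Their method does not cover the Euclidean norm. The discrete Fr\'echet distance, which replaces the sum by a maximum, can be computed in $o(N^2)$ time even in the Euclidean plane \cite{ABKS14}. This suggests the following question.

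\begin{center}
{\bf Question 1:} {\it Can DTW in the Euclidean plane be computed in $o(N^2)$ time?}
\end{center}

A similar situation arises in large dimension. The fastest known way to find the closest pair among $N$ points in $\R^N$ is to compute all inner products in $N^{\omega+o(1)}$ time and scan the result (see, e.g., \cite{ILLP04}). The known conditional lower bounds \cite{KM20} reach only $N^{2-o(1)}$, which in this dimension is the size of the input. In both problems the algorithm computes $N^2$ distances, although the optimal solution uses very few of them.

\begin{center}
{\bf Question 2:} {\it Must an algorithm that selects the best of many candidates pay for all of them?}
\end{center}

This is a direct sum question. Saha, Xu, Ye and Yu \cite{SXYY26} recently answered one for transformers, whose output is a \emph{sum} of many subcomputations. They showed that differentiating the output recovers the individual summands. A \emph{minimum} is harder to handle, since at a typical input its derivatives carry no information about the losing candidates.

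We extend their method to minima. On the real RAM, we answer Question 1 in the negative, and Question 2 in the affirmative for both problems.

\subsection{Our Contributions}

Our model is the real RAM of computational geometry, with $+,-,\times,/,\sqrt{\ }$ and comparisons at unit cost and no rounding. We allow randomization with error probability $1/3$. The lower bounds also hold for non-uniform algorithms with arbitrary real constants.

\begin{theorem}[Informal Theorem~\ref{thm:dtw}]\label{thm:dtw-informal}
Computing the DTW distance of two sequences of $N$ points in the Euclidean plane requires $\Omega(N^2)$ time. More generally, deciding whether a query sequence is within a given distance of one of $\ell$ other sequences requires $\Omega(\ell N^2)$ time.
\end{theorem}

The dynamic program is therefore optimal up to a constant factor, and nothing is gained by treating $\ell$ comparisons together. Combined with \cite{GS18}, the theorem shows that DTW is strictly harder under $\ell_2$ than under $\ell_1$ or $\ell_\infty$. To our knowledge, no unconditional bound beyond $\Omega(N\log N)$ was known for DTW in this model.

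\begin{theorem}[Informal Theorem~\ref{thm:cp}]\label{thm:cp-informal}
Finding the closest pair among $N$ points in $\R^d$ requires time
\[
\Omega\big(Nd^{\omega-1}/\log N\big)\ \text{ if } d\le N,
\qquad
\Omega\big(N^{\omega(1,a,1)}/\log N\big)\ \text{ if } d=N^a \text{ with } a\ge1.
\]
\end{theorem}

Here $\omega(1,a,1)$ is the exponent of multiplying an $N\times N^a$ matrix by an $N^a\times N$ matrix. For every $a\ge 1$, the bound matches the Gram matrix algorithm up to a factor $N^{o(1)}$. In particular, closest pair in dimension $N$ has exponent exactly $\omega$, whatever its value is. A recent preprint gives $\omega\le 9/4$ \cite{Ope26}.

Both theorems concern exact answers on real inputs, and the hard inputs contain very close ties. They do not apply to approximation algorithms or to the word RAM. Theorem~\ref{thm:dtw-informal} also does not apply to the variant of DTW that sums squared distances.

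\subsection{Technical Overview}

\paragraph{From a Minimum to Many Outputs.}
The starting point of \cite{SXYY26} is to attach an auxiliary variable to every quantity that one wants to recover. We do the same. We construct instances with $k$ nearly optimal candidates, where candidate $j$ has a private variable $y_j$ and beats the threshold exactly when $y_j\le F_j(x)$. An algorithm for the original problem must then test whether $y_j>F_j(x)$ for all $j$.

We run it on $y_j=F_j(x)+t_j$, where the $t_j$ are positive infinitesimals. Replacing $t_j$ by $-t_j$ changes the answer. Hence some intermediate value $g$ must have a leading term that involves $t_j$. A single value may involve many $t_j$ at once: a randomized algorithm could, for example, test the sign of the product of a random subset of them.

To separate them, we form the scalar $\Phi=\sum_g\lambda_g\ln|g|$, summed over all intermediate values. For suitable weights $\lambda_g$, it behaves like $\sum_j\gamma_j\ln t_j$ with a constant fraction of the $\gamma_j$ non-zero. The Baur--Strassen theorem \cite{BS83}, in the form with logarithm gates used in \cite{SXYY26}, computes all the derivatives
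\[
z_j=\frac{\partial\Phi}{\partial y_j}\approx\frac{\gamma_j}{y_j-F_j(x)}
\]
with constant overhead. We now have a separate output for each of $\Omega(k)$ candidates, and it remains to prove that these outputs are expensive.

\paragraph{Small Dimension.}
For DTW, the candidates are $k=\Theta(N)$ parallel diagonals of the grid. Each $F_j$ contains $\Theta(N)$ square roots, and no root occurs twice. If we treat the $z_j$ as known and solve for $y$, every choice of signs for these roots gives another solution, so there are $2^{\Omega(N^2)}$ solutions. By B\'ezout's theorem, a computation of length $s$ allows only $2^{O(s)}$.

\paragraph{Large Dimension.}
For closest pair, the candidates are $k=\Theta(N^2)$ pairs of points, and the $F_j$ are the entries of a matrix product. We look at second derivatives of the $z_j$. Each operation contributes at most two rank-one matrices to them, as in the truncation arguments of \cite{Str73b,SXYY26}. This bounds the border rank of a constant fraction of the product, and symmetry gives the rest. When $d<N$, we place $\Theta(N/d)$ instances far apart and use Sch\"onhage's asymptotic sum inequality \cite{Sch81}, again following \cite{SXYY26}.

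\subsection{Further Related Work}

\paragraph{Lower Bounds for Computation Trees.}
Ben-Or \cite{Ben83} proved $\Omega(N\log N)$ bounds for many geometric problems by counting connected components. The study of inputs where many inequalities are tight goes back to Rabin \cite{Rab72}; see also \cite{MPR94,GKMS97}. The closest technique to ours is that of Grigoriev and Karpinski \cite{GK97,Gri99} for randomized trees on hyperplane arrangements and polyhedra. They analyze leading terms under infinitesimal perturbations, and then apply the Baur--Strassen theorem and Strassen's degree bound \cite{Str73a}. Lemma~\ref{lem:extract} is a variant of this step for curved boundaries and trees with square roots. Their bounds come from the number of faces of an arrangement, while ours come from the algebraic structure of a single face.

\paragraph{Algebraic Functions.}
Shamos and Yuval \cite{SY76} showed that evaluating the mean distance among $N$ points in the plane requires $\Omega(N^2)$ operations, by counting the branches of the output function; see also \cite{Pip81}. We borrow the idea of counting branches. It cannot be applied directly to DTW, whose value on any input is a sum of only $O(N)$ square roots.

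\paragraph{Decision Problems and Matrix Multiplication.}
Lickteig \cite{Lic90} developed degree and derivative methods for deterministic decision problems in linear algebra. Recently, Chen \cite{Che26} proved that verifying a real matrix product deterministically has exponent $\omega$. Such a bound is false for randomized algorithms, which verify a product in $O(N^2)$ time \cite{Fre79}. Theorem~\ref{thm:cp-informal} shows that randomness does not give this saving for closest pair.

\section{Preliminaries}

\textbf{Notation.} We write $[n]=\{1,\dots,n\}$, $e_j$ for the $j$-th standard basis vector, and $\|\cdot\|$ for the Euclidean norm. The degree of a field extension $L$ of $K$ is $[L:K]$.

\subsection{Algebraic Computation Trees}

\begin{definition}[\cite{Ben83}]
A \emph{computation tree} is a finite rooted tree with three kinds of nodes.
\begin{enumerate}
\item A computation node has one child. It computes $\sqrt a$ or $a\circ b$ with $\circ\in\{+,-,\times,/\}$. Each operand is an input, a real constant, or the value of an ancestor.
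\item A branching node has three children, and chooses one according to the sign of an operand.
\item A leaf accepts or rejects.
\end{enumerate}
On the inputs under consideration, the tree may not divide by zero or take the root of a negative number. A \emph{randomized tree} is a probability distribution on finitely many trees, and its depth is the largest of their depths. It \emph{decides} a problem if it is correct with probability at least $2/3$ on every input.
\end{definition}

For each input size, a real RAM program that tosses coins and runs in time $s$ unrolls into a randomized tree of depth $O(s)$. Both of our proofs pass through the following problem.

\begin{definition}\label{def:test}
Let $F=(F_1,\dots,F_k)$ be a continuous semialgebraic map defined near $0\in\R^p$, with $F(0)=0$. A \emph{threshold test for $F$} is a randomized tree with inputs $(x,y)\in\R^p\times\R^k$ such that, for some $\delta>0$ and all $(x,y)\in(-\delta,\delta)^{p+k}$:
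\begin{enumerate}
\item if $y_j>F_j(x)$ for every $j$, it accepts with probability at least $2/3$;
\item if $y_j<F_j(x)$ for some $j$, it accepts with probability at most $1/3$.
\end{enumerate}
\end{definition}

\subsection{Dynamic Time Warping}

\begin{definition}
Let $P=(p_1,\dots,p_N)$ and $Q=(q_1,\dots,q_{N'})$ be sequences of points. A \emph{warping path} is a sequence of cells $(i,j)$ that starts at $(1,1)$, ends at $(N,N')$, and advances by steps $(1,0)$, $(0,1)$ or $(1,1)$. Cell $(i,j)$ lies in row $i$ and column $j$, and costs $\|p_i-q_j\|$. The least total cost of a warping path is $\DTW(P,Q)$.
\end{definition}

\subsection{Matrix Multiplication}

A tuple of matrices has \emph{rank} at most $r$ if all its members lie in the span of $r$ rank-one matrices. It has \emph{border rank} at most $r$ if it is a limit of complex tuples of rank at most $r$. Equivalently, it satisfies every polynomial equation with rational coefficients that holds for all such tuples. Border rank depends only on the span of the tuple, and we denote it by $\br$. It is subadditive under sums of spaces, and does not increase when we pass to submatrices. See \cite{BCS97} for background.

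For variable vectors $u_{c,i},v_{c,j}\in\R^m$, let $\ell\odot\ip{n,m,n}$ be the span of the bilinear forms $\ip{u_{c,i},v_{c,j}}$ with $c\in[\ell]$ and $i,j\in[n]$. It describes $\ell$ independent matrix products. The exponents $\omega$ and $\omega(1,a,1)$ are the same over $\R$ and $\mathbb C$.

\begin{fact}[\cite{Sch81,LR83}]\label{fact:asi}
For $n\ge2$, we have $\br(\ell\odot\ip{n,n,n})\ge\ell n^\omega$. If $m\ge n^a$, then $\br(\ip{n,m,n})\ge n^{\omega(1,a,1)}$.
\end{fact}

\section{Lower Bounds for Small Dimension}

\begin{theorem}[Formal Theorem~\ref{thm:dtw-informal}]\label{thm:dtw}
Suppose a randomized tree is given a number $\theta$ and sequences $Q,P_1,\dots,P_\ell$ of $N$ points in $\R^2$, and decides whether $\DTW(P_c,Q)>\theta$ for every $c\in[\ell]$. Then it has depth $\Omega(\ell N^2)$.
\end{theorem}

Let $n=\lfloor (N-2)/3\rfloor$. Let $x$ consist of the variables $b_j$ for $j\in[n]$, and $a_{c,i}$ for $c\in[\ell]$ and $n+2\le i\le 3n+1$. Write $r_{c,i,j}=\sqrt{(a_{c,i}-b_j)^2+4}$. For $(c,h)\in[\ell]\times[n]$, define
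\begin{equation}\label{eq:F}
F_{c,h}(x)=2\sum_{i=n+2}^{n+h}a_{c,i}+\sum_{j=1}^n\big(2+a_{c,n+h+j}-r_{c,n+h+j,j}\big).
\end{equation}
These $k=\ell n$ functions vanish at $x=0$. The theorem follows from two lemmas. The first is a reduction.

\begin{lemma}\label{lem:dtw-red}
A tree of depth $s$ as in Theorem~\ref{thm:dtw} yields a threshold test for \eqref{eq:F} of depth $s+O(\ell n)$.
\end{lemma}

The second is a general lower bound for threshold tests, which we prove in Section~\ref{sec:tools}.

\begin{lemma}\label{lem:degree}
Suppose $F=(F_1,\dots,F_k)$ has a threshold test of depth $s$. Then there are a field $K_0\subset\R$, a point $x$ whose coordinates are algebraically independent over $K_0$, and a set $I\subseteq[k]$ with $|I|\ge k/3$, such that
\[
\big[\,K(F_1(x),\dots,F_k(x)):K'\,\big]\le 2^{O(s)},
\]
where $K=K_0(x)$ and $K'=K(F_j(x):j\notin I)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dtw} assuming Lemmas~\ref{lem:dtw-red} and~\ref{lem:degree}]
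Apply Lemma~\ref{lem:degree} to the test from Lemma~\ref{lem:dtw-red}. The field $K$ is a field of rational functions over $K_0$. The polynomials $(a_{c,i}-b_j)^2+4$ are irreducible over the real field $K_0$, and no two are proportional. Hence no non-empty product of distinct ones is a square in $K$. By Kummer theory, the roots $r_{c,i,j}$ are linearly independent over $K$, and every choice of signs for them defines a $K$-automorphism of the field that they generate.

The function $F_{c,h}$ contains the $n$ roots $r_{c,i,j}$ with $i-j=n+h$, and these occur in no other function. Consider the $2^{n|I|}$ automorphisms that change signs only among the roots of the functions indexed by $I$. They fix $K'$. By linear independence, they send the tuple $(F_{c,h}(x))_{(c,h)\in I}$ to pairwise distinct tuples. So the degree in Lemma~\ref{lem:degree} is at least $2^{n|I|}\ge2^{\ell n^2/3}$. Therefore $s+O(\ell n)=\Omega(\ell n^2)$.
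\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dtw-red}]
Given $(x,y)$, we set $\theta=5n+1$ and build the following sequences. With $C=(-1,0)$ and $B=(2,0)$, the query is
\[
Q=\big(C,\ \underbrace{B,\dots,B}_{n},\ (b_1,2),\dots,(b_n,2),\ C\big).
\]
We call its first and last columns \emph{outer}, and the other $2n$ columns \emph{inner}. Fix $c$ and omit it from the notation. The sequence $P=P_c$ consists of the points $(a_i,0)$ for $i\in[3n+1]$. The $a_i$ with $i\ge n+2$ are part of $x$. Taking $y_{n+1}=0$, we define the others by
\[
a_i=\frac{y_i-y_{i-1}}2\quad(2\le i\le n+1),\qquad a_1=-\sum_{i=2}^{3n+1}a_i .
\]
All sequences together can be built with $O(\ell n)$ operations.

For $h\in[n]$, let $\pi_h$ be the following warping path. It matches rows $1,\dots,h$ to the first column. It matches the next $2n$ rows, one each, to the inner columns. It matches the remaining $n+1-h$ rows to the last column.

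\begin{claim}
For $(x,y)$ close enough to $0$, some $\pi_h$ is an optimal warping path.
\end{claim}

\begin{proof}
At $(x,y)=0$, a cell costs $1$ in an outer column and $2$ in an inner column. So the cost of a path is its number of cells plus its number of inner cells. A path visits every row and every column, so its cost is at least $(3n+1)+2n$. Equality holds exactly when it has one cell in each row and one cell in each inner column. These are the paths $\pi_1,\dots,\pi_n$. Every other path costs at least $5n+2$. There are finitely many paths, and their costs are continuous in $(x,y)$.
\end{proof}

Near $0$, the point $(a_i,0)$ is at distance $1+a_i$ from $C$, at distance $2-a_i$ from $B$, and at distance $r_{i,j}$ from $(b_j,2)$. To compute the cost of $\pi_h$, we charge $1+a_i$ to every row and then correct the rows matched to inner columns. Since $\sum_ia_i=0$, this gives
\[
\mathrm{cost}(\pi_h)=3n+1+\sum_{i=h+1}^{n+h}(1-2a_i)+\sum_{j=1}^n\big(r_{n+h+j,j}-1-a_{n+h+j}\big).
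\]
By telescoping, $-2\sum_{i=h+1}^{n+1}a_i=y_h$. Comparing with \eqref{eq:F}, we get
\[
\mathrm{cost}(\pi_h)=\theta+y_h-F_h(x).
\]
Thus all the distances $\DTW(P_c,Q)$ exceed $\theta$ if and only if $y_{c,h}>F_{c,h}(x)$ for all $c$ and $h$.

Finally, we pad each sequence to length $N$ by appending at least one copy of $Z=(0,10n)$. A cell that matches $Z$ to a different point costs more than $5n+2$, so no optimal path uses one. Cells that match $Z$ to $Z$ are free. The padding therefore leaves the distances unchanged.
\end{proof}

\section{Tools for Algebraic Computation Trees}\label{sec:tools}

Throughout this section, we fix a threshold test of depth $s$ for $F=(F_1,\dots,F_k)$, with $\delta$ as in Definition~\ref{def:test}.

We first choose the input. Let $K_0\subset\R$ be the field generated by $\delta$, the constants of the trees, and the coefficients of a semialgebraic description of $F$. It is countable. So we can pick $x\in\R^p$ whose coordinates are algebraically independent over $K_0$, such that all coordinates of $x$ and $F(x)$ lie in $(-\delta,\delta)$. Let $K=K_0(x)$, and let $R_0$ be the field of real numbers that are algebraic over $K$. It is real closed and contains every $F_j(x)$. The partial derivatives with respect to $x$ extend uniquely from $K$ to derivations $\partial_1,\dots,\partial_p$ of $R_0$.

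Order $\Q^k$ lexicographically. Let $\cR$ be the field of Hahn series $g=\sum_{\gamma\in\Q^k}c_\gamma t^\gamma$, with $c_\gamma\in R_0$ and well-ordered support. For $g\ne0$, let $\nu(g)\in\Q^k$ be the least exponent of $g$, and give $g$ the sign of the corresponding coefficient. Then $\cR$ is a real closed field \cite{All87}. We call $g$ \emph{bounded} if it has no negative exponent, and \emph{infinitesimal} if all its exponents are positive. The \emph{residue} of a bounded series is $c_0$. Taking residues is a ring homomorphism.

Write $t_j=t^{e_j}$, which is a positive infinitesimal. Our input is $(x,y)$ with
\[
y_j=F_j(x)+t_j\qquad(j\in[k]).
\]
We extend each $\partial_a$ to $\cR$ coefficient by coefficient, and we let $D_j=\partial/\partial t_j$ act term by term. These are derivations of $\cR$. The derivation $D_j$ vanishes on $R_0$, and $D_jy_i$ is $1$ if $i=j$ and $0$ otherwise. The operators $\partial_a$ and $t_jD_j$ create no new exponents, so they map infinitesimals to infinitesimals. Comparing leading terms shows that for $g\neq0$,
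\begin{equation}\label{eq:logder}
t_j\,\frac{D_jg}{g}=\nu(g)_j+\text{an infinitesimal}.
\end{equation}

Our main tool turns the one-bit test into a program with many outputs.

\begin{lemma}\label{lem:extract}
There are a set $I\subseteq[k]$ with $|I|\ge k/3$ and a straight-line program with $S=O(s)$ operations from $\{+,-,\times,/,\sqrt{\ }\}$ and constants from $K_0$, with the following properties. On input $(x,y)$, the program divides only by non-zero values and takes roots only of positive values. For every $i\in I$, it computes a value $z_i$ with
\[
t_iz_i=\gamma_i+\eps_i,
\]
where $\gamma_i$ is a non-zero rational number and $\eps_i$ is infinitesimal.
\end{lemma}

\begin{proof}
Let $y^{(j)}$ be $y$ with its $j$-th coordinate replaced by $F_j(x)-t_j$. The test is supported on finitely many trees, so its correctness is a first-order statement with parameters in $K_0$. By Tarski's transfer principle \cite{BCR98}, this statement holds over $R_0$ and hence over $\cR$. So the test accepts $(x,y)$ with probability at least $2/3$, and accepts each $(x,y^{(j)})$ with probability at most $1/3$. By averaging, we can fix one tree and a set $I$ with $|I|\ge k/3$, such that the tree answers differently on $(x,y)$ and $(x,y^{(j)})$ for every $j\in I$.

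Consider the run of this tree on $(x,y)$. Its \emph{registers} are the inputs and constants that it reads and the values that it computes. There are at most $3s$ of them.

\begin{claim}\label{clm:flip}
For every $j\in I$, some non-zero register $g$ has $\nu(g)_j\ne0$.
\end{claim}

\begin{proof}
Suppose not. Let $\cR_j$ be the subfield of series in which every exponent $\gamma$ has $\gamma_j\in\mathbb Z$. Let $\sigma$ be the automorphism of $\cR_j$ that multiplies the coefficient of $t^\gamma$ by $(-1)^{\gamma_j}$. It fixes $R_0$ and sends $y$ to $y^{(j)}$. By our assumption, it preserves the leading term, and hence the sign, of every register that lies in $\cR_j$.

We show by induction along the run that every register $g$ lies in $\cR_j$, and that the run on $(x,y^{(j)})$ visits the same nodes and has $\sigma(g)$ in place of $g$. This is immediate for inputs, constants, field operations and branching nodes. Suppose $g=\sqrt a$ with $a\neq0$. Write $a=ct^\gamma(1+\eps)$, where $c>0$, $\gamma_j=0$, and $\eps\in\cR_j$ is infinitesimal. The binomial series shows that $g=\sqrt c\,t^{\gamma/2}(1+\eps)^{1/2}$ lies in $\cR_j$. Moreover, $\sigma(g)$ is positive and its square is $\sigma(a)$, so $\sigma(g)=\sqrt{\sigma(a)}$. The two runs thus reach the same leaf, which contradicts $j\in I$.
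\end{proof}

Delete the branching nodes from the run, and replace every register whose value is zero by the constant $0$. This gives a straight-line program. From now on, $g$ and $h$ range over its non-zero registers. By Claim~\ref{clm:flip}, we can choose rational weights $\lambda_g$ such that $\gamma_j:=\sum_g\lambda_g\nu(g)_j$ is non-zero for every $j\in I$: we need only avoid finitely many hyperplanes. Define
\[
z_j=\sum_g\lambda_g\frac{D_jg}{g}.
\]
By \eqref{eq:logder}, $t_jz_j-\gamma_j$ is infinitesimal.

It remains to compute the $z_j$. They are the partial derivatives of $\sum_g\lambda_g\ln|g|$ with respect to $y$, so we use the Baur--Strassen construction. Going through the registers in reverse order, compute
\[
\bar g=\frac{\lambda_g}{g}+\sum_h\bar h\,\frac{\partial h}{\partial g}.
\]
The sum has one term for each use of $g$ as an operand of a computed register $h$, and $\partial h/\partial g$ is the partial derivative of that one operation. This derivative is $\pm1$, the other operand, $1/b$ or $-h/b$ when $h=a/b$, or $1/(2h)$ when $h=\sqrt g$. All denominators are non-zero, and the total cost is $O(s)$.

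Multiply the equation for $\bar g$ by $D_jg$ and sum over $g$. The chain rule gives
\[
\sum_g\bar g\,D_jg=z_j+\sum_{h\text{ computed}}\bar h\,D_jh .
\]
The terms of the computed registers cancel. Among the inputs and constants, only $y_j$ has a non-zero derivative, and the run reads $y_j$ whenever $j\in I$. Hence $z_j=\bar y_j$ for all $j\in I$.
\end{proof}

Fix $I$ and the program from Lemma~\ref{lem:extract}. For $i\in I$ and $j\in[k]$, differentiating $z_i=(\gamma_i+\eps_i)/t_i$ gives
\begin{equation}\label{eq:M}
M_{ij}:=t_it_jD_jz_i=\begin{cases}-\gamma_i+\text{an infinitesimal}&\text{if }i=j,\\ \text{an infinitesimal}&\text{if }i\ne j.\end{cases}
\end{equation}
So the square submatrix $M_I$ with columns in $I$ is invertible, and its inverse has bounded entries.

We can now prove the degree bound. We use B\'ezout's inequality in the following form: a system of $r$ polynomial equations in $r$ unknowns, with degrees $d_1,\dots,d_r$, has at most $d_1\cdots d_r$ isolated solutions over an algebraically closed field \cite[Chapter 8]{BCS97}.

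\begin{proof}[Proof of Lemma~\ref{lem:degree}]
Let $w_j=z_j$ for $j\in I$, and $w_j=t_j$ for $j\notin I$. Let $E_0=K'(w_1,\dots,w_k)\subset\cR$. This field contains $x$ and every $y_j$ with $j\notin I$. Let $E$ be generated over $E_0$ by the $y_i$ with $i\in I$ and the $S$ values of the program. We bound $[E:E_0]$ from both sides.

\emph{Upper bound.} Introduce an unknown for each of these $|I|+S$ generators. For each operation of the program, write an equation of the form
\[
u=a\pm b,\qquad u=ab,\qquad ub=a,\qquad\text{or}\qquad u^2=a.
\]
Add $|I|$ linear equations which say that the outputs equal the elements $z_i\in E_0$. This is a square system over $E_0$, and the generators form a solution.

We check that the Jacobian is invertible at this solution. The Jacobian of the first $S$ equations with respect to the $S$ computed values is triangular. Its diagonal entries have the form $1$, $b$ or $2u$, and are non-zero. So the kernel of the linearization of these equations has dimension $|I|$. For $j\in I$, the derivation $D_j$ vanishes on their coefficients, so applying $D_j$ to the solution gives a kernel vector. These $|I|$ vectors are independent, as their $y$-coordinates show. On them, the linearization of the last $|I|$ equations is the matrix $(D_jz_i)_{i,j\in I}$, which is invertible by \eqref{eq:M}.

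The solution is therefore algebraic over $E_0$, and all of its $[E:E_0]$ conjugates are isolated solutions. By B\'ezout's inequality, $[E:E_0]\le2^S$.

\emph{Lower bound.} The vectors $\nu(w_j)=\pm e_j$ are linearly independent. So in a non-zero polynomial in $w_1,\dots,w_k$ over $K'$, a unique monomial has the least exponent. It follows that every bounded element of $E_0$ has its residue in $K'$.

Choose a basis of $K(F_1(x),\dots,F_k(x))$ over $K'$ that consists of monomials in the $F_i(x)$ with $i\in I$. The same monomials in the $y_i$ are bounded elements of $E$, and their residues are the basis elements. Suppose they satisfied a non-trivial linear relation over $E_0$. Divide it by a coefficient whose least exponent is smallest. All coefficients are then bounded, and one equals $1$. Taking residues gives a non-trivial relation over $K'$ among the basis elements, which is impossible. Hence
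\[
[K(F_1(x),\dots,F_k(x)):K']\le[E:E_0]\le2^S.\qedhere
\]
\end{proof}

Our last tool is for polynomial thresholds, where the degree bound says nothing.

\begin{lemma}\label{lem:hessian}
Suppose $F_1,\dots,F_k$ are quadratic forms with Hessians $H_1,\dots,H_k$, and $F$ has a threshold test of depth $s$. Then there is a subspace $\cW\subseteq\R^k$ of dimension at least $k/3$ such that $\{\sum_jw_jH_j:w\in\cW\}$ has border rank $O(s)$.
\end{lemma}

\begin{proof}
For $g\in\cR$, let $\nabla g=(\partial_ag)_a$ and $H(g)=(\partial_a\partial_bg)_{a,b}$. Then $H(y_j)=H_j$, and $H$ vanishes on constants and on the coordinates of $x$. For an operation $u=ab$, we have
\[
H(u)=aH(b)+bH(a)+\nabla a\,\nabla b^\top+\nabla b\,\nabla a^\top .
\]
The same identity applies to a division, written as $a=ub$, and to a square root, written as $a=uu$. Let $\cQ$ be the $\cR$-span of the at most $2S$ outer products that occur in these identities.

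Modulo $\cQ$, the map $g\mapsto H(g)$ obeys the first-order chain rule at every operation of the program. So does the map $g\mapsto\sum_j(D_jg)H_j$, and the two maps agree on inputs and constants. By induction, they agree modulo $\cQ$ on every value of the program. Apply this to $z_i$ and multiply by $t_i$. Since $t_iH(z_i)=H(t_iz_i)=H(\eps_i)$, we obtain
\begin{equation}\label{eq:slices}
\sum_{j=1}^kW_{ij}H_j-H(\eps_i)\in\cQ\qquad(i\in I),\qquad\text{where }W_{ij}=M_{ij}/t_j .
\end{equation}
The entries of $H(\eps_i)$ are infinitesimal.

We normalize $W$ before taking residues. For a set $J$ of $|I|$ columns, let $W_J$ be the corresponding square submatrix. The matrix $W_I^{-1}=\mathrm{diag}(t_i)_{i\in I}\,M_I^{-1}$ has bounded entries. Choose $J$ to maximize $|\det W_J|$, and let $W'=W_J^{-1}W$. By Cramer's rule, the entries of $W'$ have absolute value at most $1$, and $W'_J$ is the identity. Also, $W_J^{-1}=W'_IW_I^{-1}$ has bounded entries.

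Combine the relations \eqref{eq:slices} using $W_J^{-1}$. We find that each matrix $\sum_jW'_{ij}H_j$ differs from a member of $\cQ$ by a matrix with infinitesimal entries. These members of $\cQ$ form a bounded tuple of rank at most $2S$ over $\cR$. Every rational polynomial equation for rank at most $2S$ holds for this tuple, and therefore for its residue. Let $\cW$ be the real row space of the residue of $W'$. It has dimension $|I|$, and the corresponding space of matrices has border rank at most $2S$.
\end{proof}

\section{Lower Bounds for Large Dimension}

\begin{theorem}[Formal Theorem~\ref{thm:cp-informal}]\label{thm:cp}
Suppose a randomized tree is given a number $\theta$ and $N$ points in $\R^d$, and decides whether all pairwise distances exceed $\theta$. Then its depth is
\begin{enumerate}
\item $\Omega(Nd^{\omega-1}/\log N)$ if $11\le d\le N$;
\item $\Omega(N^{\omega(1,a,1)}/\log N)$ if $d=\lceil N^a\rceil$ for a fixed $a\ge1$.
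\end{enumerate}
\end{theorem}

We begin with the reduction to a threshold test. It perturbs two regular simplices in orthogonal subspaces, a configuration familiar from work on closest pair (see \cite{DKL19}).

\begin{lemma}\label{lem:cp-red}
Let $n\ge2$, $2\ell n\le N$ and $m+3n+3\le d$, and let $\eta=1/(2\sqrt n)$. A tree of depth $s$ as in Theorem~\ref{thm:cp} yields a threshold test of depth $s+O(Nd)$ for the $\ell n^2$ quadratic forms
\[
F_{c,i,j}=\ip{u_{c,i},v_{c,j}}/\eta\qquad(c\in[\ell],\ i,j\in[n]),
\]
where $u_{c,i},v_{c,j}\in\R^m$.
\end{lemma}

\begin{proof}
Fix $c$ and omit it from the notation. Let $\rho=1/(2n)$, and let $f_i=e_i-\frac1n(1,\dots,1)\in\R^n$. Then $\|f_i\|^2=1-1/n$, and $\ip{f_i,f_{i'}}=-1/n$ for $i\ne i'$. Write $y_i=(y_{i,1},\dots,y_{i,n})$. Define $2n$ points in $\R^{m+3n+2}$ by
\begin{align*}
A_i&=\Big(f_i,\ 0,\ u_i,\ y_i,\ \sqrt{\rho-\|u_i\|^2-\|y_i\|^2},\ 0\Big),\\
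B_j&=\Big(0,\ f_j,\ v_j,\ -\eta e_j,\ 0,\ \sqrt{\rho-\|v_j\|^2-\eta^2}\Big).
\end{align*}
Since $\eta^2<\rho$, the roots are defined when $u$, $v$ and $y$ are small.

In each point, the last four blocks together have squared norm $\rho$. So every point has squared norm $1-1/(2n)$. Set $\theta=\sqrt{2-1/n}$. Two of the points are then at distance more than $\theta$ exactly when their inner product is negative. For $i\ne i'$, the Cauchy--Schwarz inequality gives $\ip{A_i,A_{i'}}\le-1/n+\rho<0$, and the same holds for two distinct points $B_j$. For the remaining pairs,
\[
\ip{A_i,B_j}=\ip{u_i,v_j}-\eta y_{i,j},
\]
which is negative exactly when $y_{i,j}>F_{i,j}$.

Append a coordinate with value $4c$ to the points of the $c$-th group. Points in different groups are then at distance at least $4>\theta$. Pad with zero coordinates, and with fixed points far from all others, to get $N$ points in $\R^d$. The construction takes $O(Nd)$ operations.
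\end{proof}

Lemma~\ref{lem:hessian} recovers only part of the matrix products. The next lemma shows that this suffices. For a subspace $\cW\subseteq\R^{\ell n^2}$, let
\[
T(\cW)=\Big\{\sum_{c,i,j}w_{c,i,j}\ip{u_{c,i},v_{c,j}}:w\in\cW\Big\}.
\]

\begin{lemma}\label{lem:cover}
Let $k=\ell n^2$. If $\dim\cW\ge k/3$, then $\br(\ell\odot\ip{n,m,n})\le O(\log k)\cdot\br(T(\cW))$.
\end{lemma}

\begin{proof}
Consider the group $G$ generated by negating one vector $u_{c,i}$ or $v_{c,j}$, permuting the indices $i$ or the indices $j$ within one product, and permuting the products. It acts on $\R^k$ by signed permutation matrices. Each $g\in G$ comes from a change of variables, so $\br(T(g\cW))=\br(T(\cW))$.

Let $\Pi$ be the orthogonal projection onto $\cW$, and average $g\Pi g^\top$ over $g\in G$. Any two coordinates of $\R^k$ are separated by a negation, so the average is diagonal. The group is transitive on coordinates, so the diagonal is constant. By taking traces, the average is $(\dim\cW)/k$ times the identity.

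Let $\cU\subseteq\R^k$ have codimension $r$, and let $\Pi'$ be the orthogonal projection onto $\cU^\perp$. By averaging, some $g$ satisfies $\operatorname{tr}(\Pi'g\Pi g^\top\Pi')\ge r/3$. This matrix has eigenvalues in $[0,1]$, so its rank is at least $r/3$. Its image lies in $\Pi'(g\cW)$, so $\cU+g\cW$ has codimension at most $2r/3$. Starting from $\cU=0$ and repeating, we write $\R^k$ as a sum of $O(\log k)$ translates of $\cW$. The lemma follows from subadditivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cp}]
Let $s$ be the depth of the tree. Lemma~\ref{lem:read} in the appendix gives the elementary bound $s=\Omega(Nd)$, so the test from Lemma~\ref{lem:cp-red} has depth $O(s)$. Apply Lemma~\ref{lem:hessian} to it. In the Hessian of $F_{c,i,j}$, the submatrix with rows indexed by $u$ and columns indexed by $v$ is the matrix of the bilinear form $\ip{u_{c,i},v_{c,j}}/\eta$. Hence $\br(T(\cW))=O(s)$ for some $\cW$ of dimension at least $\ell n^2/3$. Lemma~\ref{lem:cover} then gives
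\[
\br(\ell\odot\ip{n,m,n})=O(s\log N).
\]

For the first bound, take $n=m=\lfloor(d-3)/4\rfloor$ and $\ell=\lfloor N/(2n)\rfloor$. By Fact~\ref{fact:asi}, the left side is at least $\ell n^\omega=\Omega(Nd^{\omega-1})$.

For the second, take $\ell=1$, $n=\lfloor N/8\rfloor$ and $m=d-3n-3$. For $N\ge24$ we have $m\ge d/2\ge n^a$. By Fact~\ref{fact:asi}, the left side is at least $n^{\omega(1,a,1)}=\Omega(N^{\omega(1,a,1)})$.
\end{proof}

\section{Discussion and Open Questions}

We have determined the real RAM complexity of DTW in the Euclidean plane up to a constant factor, and the exponent of closest pair in every dimension $N^a$ with $a\ge1$. In both cases, an algorithm that outputs one bit can be differentiated into a program that handles a constant fraction of the candidates separately. Lemmas~\ref{lem:degree} and~\ref{lem:hessian} apply to any problem in which many candidates can be tied and then perturbed independently.

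Several questions remain. First, our DTW bound relies on the square roots in the objective. We have no comparable unconditional bound for squared distances or for points on a line.

Second, for $d<N$ there is a gap between our bound of roughly $Nd^{\omega-1}$ for closest pair and the cost of computing the Gram matrix. Our method seems unable to close it, since only $O(Nd)$ ties can be perturbed independently.

Finally, the lower bound of \cite{SXYY26} allows $\exp$ and $\ln$ gates in the algorithm, while ours allow only square roots. B\'ezout's inequality does not apply to such gates. Does Theorem~\ref{thm:dtw} still hold with them?

\appendix
\section{Omitted Proofs}

\begin{lemma}\label{lem:read}
For $N\ge2$, every tree as in Theorem~\ref{thm:cp} has depth $\Omega(Nd)$.
\end{lemma}

\begin{proof}
Take $\lfloor N/2\rfloor$ pairs of points, where the two points of each pair differ by $(1,\dots,1)$. Place the pairs, and the leftover point if there is one, far from each other. Let $\theta=\sqrt{d-1/2}$. All distances exceed $\theta$.

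Now change one coordinate of one paired point to agree with its partner. That pair is then at distance $\sqrt{d-1}<\theta$, so the answer changes. On the original input, the tree must therefore read this coordinate with probability at least $1/3$. There are $2\lfloor N/2\rfloor d$ such coordinates, and each node reads at most two inputs. So the depth is at least $\lfloor N/2\rfloor d/3$.
\end{proof}

\end{document}
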